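\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{coro}[teor]{Corollary}
\newtheorem{prop}[teor]{Proposition}
\theoremstyle{definition}
\newtheorem{obse}[teor]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\dv}{div}

\title[Optimal boundary curvature estimates]{Optimal boundary curvature estimates for constant mean curvature graphs in $M\times\R$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the best lower bound for the geodesic curvature of the boundary of a constant mean curvature graph in $M\times\R$ in terms of its height, its contact angle and a lower bound for the curvature of $M$. We also find the best bound when $M$ has constant curvature and the contact is orthogonal; for tall graphs it is strictly larger, and only the horizontal unduloids attain it. Both results cover all possible heights and improve estimates of Manzano. As an application, we classify the embedded constant mean curvature tori in $\Sp^2\times\R$.
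\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $M$ be a Riemannian surface. By Alexandrov reflection, a compact embedded surface with constant mean curvature $H>0$ in $M\times\R$ is a bigraph: it consists of a graph over a domain $\Omega\subset M$ and of its mirror image in a slice. This paper determines how much $\p\Omega$ can bend, given the height of the surface and a lower bound $c$ for the Gaussian curvature $K_M$ on $\Omega$. We assume $4H^2+c>0$ throughout, and write $\M^2(c)$ for the complete simply connected surface of curvature $c$.

Let $h$ be the height function of a surface $\Sigma$, let $N$ be the unit normal for which the mean curvature is $H$, and let $E_3$ be the unit vertical field. We put $\nu=-\langle N,E_3\rangle$, with the sign opposite to that in \cite{Man}, and $s=\sqrt{1-\nu^2}$. By an \emph{$H$-graph} we mean a connected, metrically complete, immersed surface with mean curvature $H$ and bounded height, smooth up to its non-empty boundary, such that $h=0$ on $\p\Sigma$ and $h>0$, $\nu>0$ in the interior. The projection of $\Sigma$ to $M$ need not be injective, and hypotheses on $K_M$ refer only to its image. If $\nu=0$ along $\p\Sigma$, we call $\Sigma$ a \emph{half bigraph}. The geodesic curvature $\kappa_g$ of $\p\Sigma$ in $M$ is taken with respect to the outer conormal, which is opposite to the horizontal part of $N$.

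Suppose that $\Sigma$ is compact and that $\nu=\nu_0\in[0,1)$ along $\p\Sigma$, and let $s_0=\sqrt{1-\nu_0^2}$. The estimate of Aledo, Espinar and G\'alvez \cite{AEG} bounds the height of $\Sigma$ by
\[\alpha(\nu_0)=\int_{\nu_0}^1\frac{4H\,d\nu}{4H^2+cs^2},\]
and we abbreviate $\alpha=\alpha(0)$. Manzano \cite{Man} proved that
\begin{equation}\label{eq:man}
h\leq m\,\alpha(\nu_0)\quad\Longrightarrow\quad\kappa_g\geq\frac{(4-8m)H^2+cs_0^2}{4mHs_0},\qquad\text{if } 0<m\leq\tfrac12\text{ or }m=1.
\end{equation}
For $m\le\frac12$ he also treated properly embedded bigraphs in $\M^2(c)\times\R$, extending a theorem of Ros and Rosenberg \cite{RR} on the case $c=0$, $m=\frac12$. More recently, Lian and Sicbaldi \cite{LS} obtained the sign of the boundary curvature for more general Euclidean capillary problems. We know of no improvement of \eqref{eq:man}. In particular, a height bound with $\frac12<m<1$ gave no more information than the case $m=1$.

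Our main results, which hold for every $0<m\leq1$, are the following.
\begin{itemize}
\item If $K_M\geq c$ and $h\leq m\,\alpha(\nu_0)$, then
\[\kappa_g\geq\kappa_1(m,\nu_0):=\frac{(c+\beta^2)s_0-\beta\sqrt{4H^2+(c+\beta^2)s_0^2}}{2H},\]
where $\beta\in(-\infty,+\infty]$ is determined by
\[\int_{\nu_0}^1\frac{2H}{4H^2+cs^2}\Bigl(1+\frac{\beta s}{\sqrt{4H^2+(c+\beta^2)s^2}}\Bigr)d\nu=m\,\alpha(\nu_0).\]
This bound is optimal for all $(c,H,m,\nu_0)$, and it is strictly better than what \eqref{eq:man} gives unless $m\in\{\frac12,1\}$. If $\nu_0=0$, compactness is not needed, whatever $M$ is (Theorem~\ref{thm:general} and Proposition~\ref{prop:sharp}).
\item If $M=\M^2(c)$, $\nu_0=0$ and $h\leq m\alpha$, then also
\[\kappa_g\geq\kappa_2(m):=\frac{4H^2+c}{4H}\Bigl(1+\frac{\tanh((1-m)k\alpha)}{\tanh(mk\alpha)}\Bigr)-2H,\qquad k^2=\frac{c(4H^2+c)}{16H^2}.\]
The quotient is real for either sign of $c$, and means $\frac{1-m}{m}$ if $c=0$. For half bigraphs in $\M^2(c)\times\R$, the optimal bound is $\kappa_1(m,0)$ if $m\leq\frac12$ and $\kappa_2(m)$ if $m\geq\frac12$. For $\frac12\leq m<1$, equality characterizes the horizontal unduloids of Manzano and Torralbo \cite{MT1,MT2} (Theorem~\ref{thm:homogeneous} and Proposition~\ref{prop:low}).
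\end{itemize}
Neither inequality requires the angle to be constant along the whole boundary. The examples proving optimality in the first item are compact and embedded. In the second item they are properly embedded if $c\leq0$ and $m\geq\frac12$. In the remaining cases we use immersed bigraphs, and we do not know whether embeddedness would allow a better constant.

The first estimate belongs, like those in \cite{RR,Man}, to the method of Payne and Philippin \cite{PP}. We build the auxiliary function from a family of invariant solutions, an idea used by Agostiniani, Borghini and Mazzieri \cite{ABM} for the torsion equation. The second estimate comes from a sharp pointwise bound for the Abresch--Rosenberg differential (Theorem~\ref{thm:pointwise}). In $\R^3$ it says that both principal curvatures of an $H$-graph are at most $\nu/h$. For minimal graphs in $\R^3$ this inequality is due to Li and Wu \cite[Lemma 2.1]{LW}. Our Lemma~\ref{lem:identity} extends their differential identity, and we use it, as they do, in a Schwarz lemma argument of Ahlfors--Yau type.

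In Section~\ref{sec:tori} we deduce that the tori listed in \cite{MT2} are the only embedded constant mean curvature tori in $\Sp^2\times\R$, as expected by Castro-Infantes, Manzano and Torralbo \cite[\S1]{CMT}. This is the counterpart of the theorems of Brendle \cite{Bre} and Andrews and Li \cite{AL} in $\Sp^3$.

\section{Model surfaces in $\M^2(c)\times\R$}\label{sec:models}

\noindent We describe here the two families of surfaces that give the optimal constants. Throughout the paper we write
\[\ell=H+\frac{cs^2}{4H}>0,\qquad b=H+\frac{c}{4H},\qquad g(\nu)=\int_0^\nu\frac{d\nu}{\ell},\]
so that $\alpha(\nu_0)=g(1)-g(\nu_0)$.

\subsection{Invariant surfaces}
For $\beta\in\R$ and $s$ in a neighborhood of $[-1,1]$, define
\[\rho=\sqrt{4H^2+(c+\beta^2)s^2},\qquad\lambda=\lambda_\beta(s)=\frac{\rho(\rho-\beta s)}{2H}.\]
Since $\rho^2-\beta^2s^2=4H\ell$, we have
\begin{equation}\label{eq:ratio}
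\frac{\ell}{\lambda}=\frac12\Bigl(1+\frac{\beta s}{\rho}\Bigr)\in(0,1).
\end{equation}
Differentiation gives $s\lambda_s/\lambda=2-4H^2/\rho^2-2H/\lambda$, while \eqref{eq:ratio} gives $H/\rho^2=1/\lambda-\ell/\lambda^2$. Therefore
\begin{equation}\label{eq:ode}
s\lambda\lambda_s=2\lambda^2-6H\lambda+4H\ell.
\end{equation}
The limit $\lambda_\infty=\ell$ also solves \eqref{eq:ode}.

Over a metric $dr^2+j(r)^2d\theta^2$, the graph of a function of $r$ with derivative $-s/\sqrt{1-s^2}$ has mean curvature $H$ if and only if
\begin{equation}\label{eq:rot}
(js)'=2Hj.
\end{equation}
Take $r=\int_0^sds/\lambda$ and $j=\rho/\lambda$. Then $sj'/j=2H-\lambda$, which is \eqref{eq:rot}. Differentiating once more and using \eqref{eq:ode}, we get $j''+cj=0$. Letting $-1\leq s\leq1$, we obtain an invariant surface $N_\beta$ in $\M^2(c)\times\R$. Its profile is an arch, with top at $s=0$ and vertical ends at $s=\pm1$. For $c=0$ and $\beta\neq0$, it is a piece of a nodoid. We let $N_\infty$ be the upper half of the rotational $H$-sphere.

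The drop in height from $s=0$ to $s=s_0$ is $\int_{\nu_0}^1d\nu/\lambda_\beta$. By \eqref{eq:ratio}, the equation
\begin{equation}\label{eq:beta}
\int_{\nu_0}^1\frac{d\nu}{\lambda_\beta}=m\,\alpha(\nu_0)
\end{equation}
defines an increasing homeomorphism $\beta\mapsto m$ from $(-\infty,+\infty]$ onto $(0,1]$, which sends $0$ to $\frac12$. The level curve $s=s_0$ has geodesic curvature
\[-\frac{j'}{j}=\frac{\lambda_\beta(s_0)-2H}{s_0}=\kappa_1(m,\nu_0),\]
a continuous and strictly decreasing function of $m$.

\begin{obse}
The bound in \eqref{eq:man} is $(\ell(s_0)/m-2H)/s_0$. By \eqref{eq:beta}, $m$ is a weighted mean of $\ell/\lambda_\beta$ over $0\leq s\leq s_0$. If $m<\frac12$, then $\beta<0$ and $\ell/\lambda_\beta$ is strictly decreasing in $s$. Hence $\lambda_\beta(s_0)>\ell(s_0)/m$, and $\kappa_1$ is strictly larger than the bound in \eqref{eq:man}. If $\frac12<m<1$, then $\kappa_1(m,\nu_0)>\kappa_1(1,\nu_0)$, and the latter is the bound in \eqref{eq:man} for $m=1$.
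\end{obse}

\subsection{Horizontal unduloids}
We will use the following existence result of Manzano and Torralbo \cite{MT1,MT2}. For each $m\in[\frac12,1)$ there is a complete $H$-surface in $\M^2(c)\times\R$, symmetric in the slice $h=0$, whose upper half $U_m$ is a half bigraph of maximum height $m\alpha$. The surface $U_m$ is an immersed strip, invariant under a translation along a horizontal geodesic, and the quotient of the strip is a compact annulus. We include among these \emph{horizontal unduloids} the cylinder $U_{1/2}=N_0$, whose double covers a rotational torus if $c>0$. For $c=0$ they are the Delaunay unduloids, and for $c\leq0$ they are properly embedded.

\section{Boundary curvature estimates in $M\times\R$}\label{sec:general}

\noindent In this section $\Sigma$ is an $H$-graph and $K_M\geq c$. Let $A$ be the shape operator of $\Sigma$ and $K$ its Gaussian curvature. At each point choose a unit vector $e_1$ with $\nabla h=se_1$, and put $a=\langle Ae_1,e_1\rangle$ and $\Lambda=|Ae_1|^2\geq a^2$. Then $\det A=2Ha-\Lambda$. The standard formulas for $h$ and $\nu$ (see \cite[Lemma 3.1]{Man}) and the Gauss equation read
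\begin{equation}\label{eq:basic}
\begin{aligned}
\Delta h&=-2H\nu,&\qquad\Delta\nu&=-\nu(4H^2-4Ha+2\Lambda+K_Ms^2),\\
\nabla\nu&=sAe_1,&K&=2Ha-\Lambda+K_M\nu^2.
\end{aligned}
\end{equation}
By Hopf's lemma, $s>0$ along $\p\Sigma$, so $e_1$ is the inner conormal there. The normal curvature of $\p\Sigma$ is $-s\kappa_g$, whence
\begin{equation}\label{eq:kg}
a=2H+s\kappa_g\quad\text{along }\p\Sigma.
\end{equation}

Consider the traceless symmetric operator
\[S=A-H\,\mathrm{id}-\frac{c}{2H}\Bigl(\nabla h\otimes\nabla h-\frac{s^2}{2}\,\mathrm{id}\Bigr),\]
and write its eigenvalues as $\pm\ell\sigma$, with $\sigma\geq0$. As $Se_1=Ae_1-\ell e_1$, we have
\begin{equation}\label{eq:Lambda}
\Lambda=2\ell a+\ell^2(\sigma^2-1).
\end{equation}
From \eqref{eq:basic}, \eqref{eq:Lambda} and $s^2\,d\ell/d\nu=-2\nu(\ell-H)$, we recover the identity on which \cite{AEG} and \cite{Man} rest:
\begin{equation}\label{eq:lapg}
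\Delta g(\nu)=-2H\nu(1+\sigma^2)-\frac{\nu s^2}{\ell}(K_M-c).
\end{equation}

To deal with non-compact surfaces we need a version of the Omori--Yau principle \cite{Yau}. No lower bound for $K$ is available, but a conformal change provides one.

\begin{lema}\label{lem:OY}
Let $u$ be continuous and bounded above on $\Sigma$. Suppose that, for some $u_0<\sup u$, the function $u$ is smooth on $\{u>u_0\}$ and $h$ has a positive lower bound there. Then there are points $q_i$ such that
\[u(q_i)\to\sup u,\qquad|\nabla u|(q_i)\to0,\qquad\limsup\Delta u(q_i)\leq0.\]
\end{lema}

\begin{proof}
Multiply the metric by $(1+\nu)^4\in[1,16]$. By \eqref{eq:basic}, the new curvature $\hat K$ satisfies
\[(1+\nu)^4\hat K=K-2\Delta\log(1+\nu)=\Lambda+2Ha+\frac{8H\nu(H-a)}{1+\nu}+K_M\nu(2-\nu).\]
This is bounded below, because $\Lambda\geq a^2$ and $K_M\geq c$. Let $\hat d$ be the new distance, and let $2r>0$ be a lower bound for $h$ on $\{u>u_0\}$. Choose $p_i$ in this set with $u(p_i)>\sup u-r^2/i$. Since $|\nabla h|\leq1$, the closed $\hat d$-ball of radius $r$ about $p_i$ is compact and misses $\p\Sigma$. The maximum of $u-\hat d(p_i,\cdot)^2/i$ on this ball is attained at an interior point $q_i$, and $u(q_i)\geq u(p_i)$. The Laplacian comparison theorem, with Calabi's barrier at cut points, bounds $|\nabla u|(q_i)$ and $\Delta u(q_i)$ from above by a constant times $1/i$.
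\end{proof}

For the rest of the section we fix $\nu_0\in[0,1)$ and assume that
\begin{equation}\label{eq:hyp}
\nu\geq\nu_0\text{ along }\p\Sigma,\quad\text{and }\Sigma\text{ is compact if }\nu_0>0.
\end{equation}
Every $H$-graph satisfies \eqref{eq:hyp} with $\nu_0=0$. The compact case of the next lemma is the estimate in \cite{AEG,Man}.

\begin{lema}\label{lem:height}
The inequality $h\leq g(\nu)-g(\nu_0)$ holds on $\Sigma$. In particular, $h\leq\alpha(\nu_0)$.
\end{lema}

\begin{proof}
Let $h_0=\sup h$, $\eps>0$ and $u=h+\eps h^2-(1+4\eps h_0)(g(\nu)-g(\nu_0))$. By \eqref{eq:lapg}, $\Delta u\geq2\eps s^2+4\eps Hh_0\nu$, which has a positive lower bound. Moreover, $u\leq0$ on $\p\Sigma$, and $u\leq h+\eps h^2$ if $\nu_0=0$. If $\sup u>0$, Lemma~\ref{lem:OY} would thus apply and give a contradiction. So $u\leq0$, and we let $\eps\to0$.
\end{proof}

\begin{teor}\label{thm:general}
Let $\Sigma$ be an $H$-graph in $M\times\R$ satisfying \eqref{eq:hyp}, with $K_M\geq c>-4H^2$. If $h\leq m\,\alpha(\nu_0)$ for some $0<m\leq1$, then
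\[\kappa_g(p)\geq\kappa_1(m,\nu_0)\]
at every $p\in\p\Sigma$ with $\nu(p)=\nu_0$. If equality holds, then a neighborhood of $p$ in $\Sigma$ has $K_M=c$ and is a piece of $N_\beta$, with $\beta$ given by \eqref{eq:beta}.
\end{teor}

\begin{proof}
Let $\lambda=\lambda_\beta(s)$ and
\[P=h-\int_{\nu_0}^{\nu}\frac{d\nu}{\lambda}.\]
This function is bounded and continuous. Where $s>0$ it is smooth, with $\nabla P=s(e_1-Ae_1/\lambda)$, and \eqref{eq:basic} and \eqref{eq:ode} give
\begin{align*}
\Delta P&=\frac{\nu}{\lambda}\Bigl(-2H\lambda+4H^2-4Ha+K_Ms^2+\Bigl(2-\frac{s\lambda_s}{\lambda}\Bigr)\Lambda\Bigr)\\
&=\frac{\nu}{\lambda}\Bigl((K_M-c)s^2+4H\ell-2H\lambda-4Ha+(6H\lambda-4H\ell)\frac{\Lambda}{\lambda^2}\Bigr).
\end{align*}
The coefficient of $\Lambda$ is positive, since $\lambda\geq\ell$. Inserting $\Lambda\geq2a\lambda-\lambda^2$, we see that the last bracket is at least $(K_M-c)s^2-8H(\lambda-\ell)(1-a/\lambda)$. In other words,
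\begin{equation}\label{eq:LP}
LP:=\Delta P+\frac{8H\nu(\lambda-\ell)}{\lambda s^2}\langle\nabla h,\nabla P\rangle\geq\frac{\nu s^2}{\lambda}(K_M-c)\geq0.
\end{equation}

We claim that $P\leq0$. Suppose that $\sup P=3\delta>0$. The height bound and \eqref{eq:beta} give $P\leq\int_\nu^1d\nu/\lambda$, so $s\geq s_1>0$ on $\{P>\delta\}$. The height also has a positive lower bound on this set, because $P\leq0$ on $\p\Sigma$, and $P\leq h$ if $\nu_0=0$. On the same set the first order coefficient of $L$ is bounded, and
\[Le^{Bh}\geq Be^{Bh}(Bs_1^2-2H)\geq1\]
for a large constant $B$. Take $\eps>0$ with $\eps e^{Bh}\leq\delta$ on $\Sigma$, and let $u=P+\eps e^{Bh}$. Then $Lu\geq\eps$ on $\{u>2\delta\}\subset\{P>\delta\}$. This contradicts Lemma~\ref{lem:OY} and proves the claim.

Since $P(p)=0$, we obtain $0\geq e_1(P)=s_0(1-a/\lambda)$ at $p$. By \eqref{eq:kg}, this is the desired inequality. In case of equality, Hopf's lemma and the strong maximum principle give $P=0$ near $p$. Then $K_M=c$ there by \eqref{eq:LP}, and $a=\lambda$. As $\nu$ is a function of $h$, the level curves project to parallel curves. Their heights, angles and geodesic curvatures $(\lambda-2H)/s$ are those of $N_\beta$.
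\end{proof}

The two ends of $N_\beta$ lie at different heights when $\beta\neq0$, so $N_\beta$ is not a half bigraph. Nevertheless, the constant cannot be improved: one side of the arch can be wrapped around a thin surface of revolution and then closed by a small cap.

\begin{prop}\label{prop:sharp}
Let $0<m\leq1$, $0\leq\nu_0<1$ and $\kappa>\kappa_1(m,\nu_0)$. There are a smooth sphere $M$ with $K_M\geq c$ and a compact embedded $H$-graph over a disk $\Omega\subset M$ such that $\inf_\Omega K_M=c$, $h\leq m\,\alpha(\nu_0)$, and $\nu=\nu_0$ and $\kappa_g<\kappa$ along the whole boundary.
\end{prop}

\begin{proof}
Choose $m'<m$ with $\kappa_1(m',\nu_0)<\kappa$, and let $j(r)$ and $s(r)$ describe the corresponding $N_\beta$. Let $s(r_0)=s_0$, and fix $r_1>r_0$ such that $j>0$ and $s'>0$ on $[0,r_1]$. Let $\sn$ be the solution of $y''+cy=0$ with $y(0)=0$ and $y'(0)=1$.

For small $\eps>0$, consider the continuous function equal to $\sn(r)$ near $0$, to $\eps j(r)$ in the middle of $[0,r_1]$, and to $\sn(r_1-r)$ near $r_1$. Its two corners are concave, and their distances to the endpoints are comparable to $\eps$. Convolve it with a non-negative even bump function of width $\eps^2$, normalized so that the convolution fixes the solutions of $y''+cy=0$. The result $j_\eps$ is smooth, is unchanged away from the corners, and satisfies $j_\eps''+cj_\eps\leq0$. Thus $dr^2+j_\eps^2d\theta^2$, with $\theta\in\R/2\pi\mathbb Z$, is a smooth metric on the sphere with curvature at least $c$. The curvature equals $c$ away from the corners.

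By \eqref{eq:rot}, the function $s_\eps=2Hj_\eps^{-1}\int_0^rj_\eps$ defines a rotational graph with mean curvature $H$ about the pole $r=0$. Up to the end of the first corner we have $s_\eps=O(\eps)$. Between the corners, $s_\eps=s+\gamma_\eps/j$ for a constant $\gamma_\eps=O(\eps)$. Hence $s_\eps$ first reaches $s_0$ at some $r_\eps\to r_0$, and $s_\eps'$ has a uniform positive lower bound between the corners. The height of the graph over $\{r\leq r_\eps\}$ is
\[\int_0^{r_\eps}\frac{s_\eps\,dr}{\sqrt{1-s_\eps^2}}\longrightarrow\int_0^{s_0}\frac{s\,ds}{\lambda_\beta\sqrt{1-s^2}}=m'\alpha(\nu_0),\]
and its boundary has $\kappa_g=-j'(r_\eps)/j(r_\eps)\to\kappa_1(m',\nu_0)$.
\end{proof}

If $\nu_0=0$, these graphs double to embedded $H$-spheres. Solving $\kappa_1(m,0)=0$, we find the exact height below which the holes of a bigraph must be convex.

\begin{coro}
Assume that $|c|<4H^2$, and let $m_0$ correspond to $\beta=c/\sqrt{4H^2-c}$ in \eqref{eq:beta}, with $\nu_0=0$. Every half bigraph with $K_M\geq c$ and $h\leq m_0\alpha$ has $\kappa_g\geq0$. This fails if $m_0$ is replaced by any larger number.
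\end{coro}

\section{Further estimates in $\M^2(c)\times\R$}\label{sec:homogeneous}

\noindent From now on $\Sigma$ is an $H$-graph in $\M^2(c)\times\R$. Recall that $k^2=cb/(4H)$, and define
\[f(x)=\frac{\sinh(2kx)}{2k},\qquad\tau(x)=\frac{\tanh(kx)}{k}.\]
These functions are real for either sign of $c$, and both mean $x$ if $c=0$. They satisfy
\[f=\frac{\tau}{1-k^2\tau^2}=\frac{\tau}{\tau'},\qquad(\log f)''=-\frac1{f^2}.\]
Since $\ell=b-k^2\nu^2/b$, we have
\begin{equation}\label{eq:fg}
\tau(g(\nu))=\frac{\nu}{b},\qquad f(g(\nu))=\frac{\nu}{\ell},\qquad f'(g(\nu))=1+\frac{c\nu^2}{2H\ell}.
\end{equation}
In particular, $f$, $\tau$ and $\tau'$ are positive on $(0,\alpha]$.

\subsection{A pointwise curvature estimate}
Let $\phi=g(\nu)-h$, which is non-negative by Lemma~\ref{lem:height}. From \eqref{eq:basic} and \eqref{eq:lapg},
\begin{equation}\label{eq:phi}
\nabla\phi=\ell^{-1}S\nabla h,\qquad|\nabla\phi|^2=\sigma^2|\nabla h|^2,\qquad\Delta\phi=\sigma^2\Delta h\leq0.
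\end{equation}
So either $\phi\equiv0$, or $\phi>0$ in the interior of $\Sigma$.

\begin{lema}\label{lem:identity}
Where $h$, $\phi$ and $\sigma$ are positive, the function $t=\sigma f(h)/f(\phi)$ satisfies
\begin{equation}\label{eq:t}
\Delta\log t=W(t^2-1),\qquad W=\frac{s^2+2H\ell f(h)f(\phi)}{f(h)^2}>0.
\end{equation}
The same holds with $(h-\eps,\phi+\eps)$ in place of $(h,\phi)$, for any constant $\eps$.
\end{lema}

\begin{proof}
The form $\langle S\cdot,\cdot\rangle$ is the real part of a constant multiple of the Abresch--Rosenberg differential, which is holomorphic \cite{AR}. Hence $\Delta\log(\ell\sigma)=2K$. On the other hand, $\nabla\log\ell=-\frac{c\nu}{2H}\nabla g(\nu)$, so \eqref{eq:basic} and \eqref{eq:lapg} give
\[\Delta\log\ell=c\nu^2(1+\sigma^2)-2(\ell-H)\frac{\Lambda}{\ell}.\]
Subtracting and using \eqref{eq:Lambda}, we obtain
\begin{equation}\label{eq:sigma}
\Delta\log\sigma=4Ha-\frac{2H\Lambda}{\ell}+c\nu^2(1-\sigma^2)=C(1-\sigma^2),\qquad C=2H\ell+c\nu^2.
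\end{equation}
Since $h+\phi=g(\nu)$, the addition formula for $\sinh$ and \eqref{eq:fg} yield
\begin{equation}\label{eq:add}
2H\nu f'(h)=Cf(h)+2H\ell f(\phi),\qquad2H\nu f'(\phi)=Cf(\phi)+2H\ell f(h).
\end{equation}
Together with \eqref{eq:phi}, this gives
\begin{align*}
\Delta\log f(h)&=-2H\nu\frac{f'(h)}{f(h)}-\frac{s^2}{f(h)^2}=-C-W,\\
\Delta\log f(\phi)&=\sigma^2\Bigl(-2H\nu\frac{f'(\phi)}{f(\phi)}-\frac{s^2}{f(\phi)^2}\Bigr)=-C\sigma^2-Wt^2.
\end{align*}
These two identities and \eqref{eq:sigma} prove \eqref{eq:t}. The shift by $\eps$ changes neither $h+\phi$ nor the derivatives of $h$ and $\phi$.
\end{proof}

\begin{teor}\label{thm:pointwise}
Every $H$-graph in $\M^2(c)\times\R$ satisfies $\sigma f(h)\leq f(\phi)$.
\end{teor}

\begin{proof}
Fix a small $\eps>0$, and let $t=\sigma f(h-\eps)/f(\phi+\eps)$ on $\{h>\eps\}$ and $t=0$ elsewhere. On $\{h>\eps\}$ we have $\eps\leq\phi+\eps\leq\alpha$. Hence $t$ is continuous, and the corresponding coefficient in \eqref{eq:t} satisfies
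\[W\geq 2H\ell\,\frac{f(\phi+\eps)}{f(h-\eps)}\geq W_0\]
for a constant $W_0>0$. The function $u=-1/\max\{t,1\}$ is bounded and continuous. On $\{t>1\}$ it is smooth, and
\[t^{-1}\Delta u+|\nabla u|^2=t^{-2}\Delta\log t\geq W_0(1-t^{-2}).\]
If $1<\sup t\leq\infty$, this contradicts Lemma~\ref{lem:OY}. So $t\leq1$, and we let $\eps\to0$.
\end{proof}

We turn to the case of equality. In what follows $t$ is the function of Lemma~\ref{lem:identity}, without shift.

\begin{lema}\label{lem:annulus}
Let $\Sigma$ be a half bigraph which is a compact annulus, or let $\Sigma=U_m$. Then $\phi>0$ and $t\equiv1$ in the interior.
\end{lema}

\begin{proof}
In the second case the metric, $h$, $\nu$ and $S$ descend to a compact annulus, and we work there. By reflection, the Abresch--Rosenberg differential extends holomorphically to the doubled torus. So it vanishes identically or nowhere. If $S\equiv0$, every critical point of $h$ has $A=H\,\mathrm{id}$ and is a non-degenerate maximum, which is impossible on an annulus by the Poincar\'e--Hopf theorem. Hence $\sigma>0$ everywhere, and $\phi>0$ in the interior by \eqref{eq:phi}.

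Along the boundary, $h=\phi=0$, $|\nabla h|=1$ and $|\nabla\phi|=\sigma$. Thus $t$ extends continuously to the boundary with value $1$. As $t>0$, equation \eqref{eq:t} rules out an interior minimum smaller than $1$ and an interior maximum larger than $1$.
\end{proof}

\begin{prop}\label{prop:unduloids}
If $\phi>0$ and $t\equiv1$ in the interior of an $H$-graph $\Sigma$, then $\Sigma$ is some $U_m$, up to coverings and ambient isometries. Moreover, the minimum of $\kappa_g$ on $\p U_m$ is $\kappa_2(m)$, and $\kappa_g$ is not constant on any arc of $\p U_m$ if $m>\frac12$.
\end{prop}

\begin{proof}
From $\sigma f(h)=f(\phi)$ we get $\phi=0$, and so $\nu=0$, along $\p\Sigma$. There $\sigma=|\nabla\phi|>0$ by Hopf's lemma. Hence the Abresch--Rosenberg differential has no zeros, and near any point there are conformal coordinates with $\langle S\cdot,\cdot\rangle=dx^2-dy^2$. In them the metric is $(\ell\sigma)^{-1}(dx^2+dy^2)$, and \eqref{eq:phi} becomes $\phi_x=\sigma h_x$, $\phi_y=-\sigma h_y$. Since $\sigma=f(\phi)/f(h)$ and $(\log\tau)'=1/f$, the variables separate:
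\[\tau(h)=X(x)e^{-v(y)},\qquad\tau(\phi)=X(x)e^{v(y)}.\]
Here $X$ and $v$ are smooth up to the boundary, where $X=0$ and $e^{2v}=\sigma$. Put $Z=X^{-1}+k^2X$. The addition formula for $\tanh$ and \eqref{eq:fg} give
\[\nu=\frac{2b\cosh v}{Z},\qquad\ell f(h)f(\phi)=\frac{b}{Z^2},\qquad\frac1{f(\phi)}-\frac1{f(h)}=-2Z\sinh v.\]
The metric is therefore $b^{-1}Z^2f(h)^2(dx^2+dy^2)$, and the equation $|\nabla h|^2=1-\nu^2$ reads
\begin{equation}\label{eq:sep}
Z^2-b\,(X'/X)^2=b\,(v')^2+4b^2\cosh^2v.
\end{equation}
Both sides must be locally constant, and they do not depend on the choice of coordinates. So they equal $4b^2\cosh^2v_0$ on all of $\Sigma$, for some $v_0\geq0$. Next, \eqref{eq:phi} and the difference of the two identities \eqref{eq:add} give
\[2f(h)^2\Delta v=2H\nu\bigl(f(h)-f(\phi)\bigr)+s^2\bigl(f'(h)-f'(\phi)\bigr)=2\nu\ell\bigl(f(h)-f(\phi)\bigr).\]
In our coordinates this is
\begin{equation}\label{eq:v}
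v''=-2b\sinh2v.
\end{equation}

Along a component of $\p\Sigma$ we may take $x=0$. The length element there is $b^{-1/2}e^{-v}|dy|$, with $|v|\leq v_0$, so by completeness $y$ can be continued over all of $\R$. By \eqref{eq:v}, $v$ oscillates between $-v_0$ and $v_0$, and it is not constant on any interval if $v_0>0$. Since $\sigma=e_1(\phi)=a/b-1$ along $\p\Sigma$, we have there
\begin{equation}\label{eq:kgv}
\kappa_g=b(1+e^{2v})-2H.
\end{equation}

Place the origin at a boundary point with $v=-v_0$, with $x>0$ in the interior. Then $v$ is determined by \eqref{eq:v} and $v'(0)=0$, and $X$ is determined near $0$ by
\[\sqrt b\,X'=\sqrt{(1+k^2X^2)^2-4b^2X^2\cosh^2v_0},\qquad X(0)=0.\]
Thus $v_0$ determines the metric, $h$, $\nu$ and $A$ near the origin. These data determine the immersion up to an ambient isometry \cite{Dan}. By analyticity and completeness, $v_0$ determines $\Sigma$ up to coverings and ambient isometries.

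By Lemma~\ref{lem:annulus}, all this applies to $U_m$. At its highest point, $\nabla h=0$, so $v'=0$ and $|v|=v_0$. At that point $h=m\alpha$ and $\phi=(1-m)\alpha\leq h$, whence
\[e^{-2v_0}=\frac{\tau((1-m)\alpha)}{\tau(m\alpha)}.\]
So every $v_0\geq0$ is realized by some $U_m$, which proves the first assertion. The others follow from \eqref{eq:kgv}.
\end{proof}

\subsection{The boundary estimate}
We now integrate Theorem~\ref{thm:pointwise} along the lines of steepest ascent.

\begin{teor}\label{thm:homogeneous}
Let $\Sigma$ be an $H$-graph in $\M^2(c)\times\R$, where $4H^2+c>0$, and suppose that $h\leq m\alpha$ for some $0<m\leq1$. Then
\[\kappa_g(p)\geq\kappa_2(m)=b\Bigl(1+\frac{\tau((1-m)\alpha)}{\tau(m\alpha)}\Bigr)-2H\]
at every $p\in\p\Sigma$ with $\nu(p)=0$. For $\frac12\leq m<1$, equality holds at some such point if and only if $\Sigma$ is $U_m$, up to coverings and ambient isometries.
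\end{teor}

\begin{proof}
Let $w=\tau(\phi)/\tau(h)$ and $w_*=\tau((1-m)\alpha)/\tau(m\alpha)$. By \eqref{eq:phi} and Theorem~\ref{thm:pointwise},
\begin{equation}\label{eq:mono}
\langle\nabla w,\nabla h\rangle\leq\frac{s^2\tau'(\phi)}{\tau(h)}\Bigl(\sigma-\frac{f(\phi)}{f(h)}\Bigr)\leq0.
\end{equation}
The integral curve of $\nabla h$ starting at $p$ enters the interior and is defined for all positive times. Along it, $h$ increases to a limit $h_1\leq m\alpha$, and the integral of $s^2$ is finite. Hence there is a divergent sequence of times at which $\nu\to1$ and $\phi\to\alpha-h_1$. As $w$ is non-increasing along the curve, it satisfies
\[w\geq\frac{\tau(\alpha-h_1)}{\tau(h_1)}\geq w_*\]
there. On approaching $p$ along the curve, $w$ tends to $e_1(\phi)=a/b-1$. So $a\geq b(1+w_*)$ at $p$, and \eqref{eq:kg} gives the estimate.

Suppose that equality holds and $\frac12\leq m<1$. Then $w\equiv w_*>0$ along the curve. Thus $\phi>0$ in the interior of $\Sigma$, and $t=1$ along the curve by \eqref{eq:mono}. Since $t\leq1$, the strong maximum principle applied to \eqref{eq:t} gives $t\equiv1$. By Proposition~\ref{prop:unduloids}, $\Sigma$ is some $U_{m'}$, with $m'\leq m$ and $\kappa_2(m')\leq\kappa_g(p)=\kappa_2(m)$. As $\kappa_2$ is strictly decreasing, $m'=m$. The converse is part of Proposition~\ref{prop:unduloids}.
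\end{proof}

\begin{obse}
Let $\frac12<m<1$. Theorem~\ref{thm:general} and its equality case, applied to $U_m$, show that $\kappa_2(m)>\kappa_1(m,0)$. By Proposition~\ref{prop:sharp}, Theorem~\ref{thm:homogeneous} therefore fails if we only assume $K_M\geq c$. The monotonicity of $\tau(x)/x$ also tells what becomes of formula \eqref{eq:man} for half bigraphs in $\M^2(c)\times\R$ in this range of $m$. It is true and optimal if $c=0$, true but not optimal if $c>0$, and false if $c<0$.
\end{obse}

\subsection{Optimality for low graphs}
Let $m<\frac12$, and let $\beta<0$ be given by \eqref{eq:beta} with $\nu_0=0$. The side $s>0$ of $N_\beta$ drops by $m\alpha$. Since $\lambda_\beta(-s)=\lambda_{-\beta}(s)$, the other side drops by $(1-m)\alpha>m\alpha$. So the part $N_\beta^+$ of $N_\beta$ above the level of the end $s=1$ is an $H$-graph of height $m\alpha$, and it attains $\kappa_1(m,0)$ along that end. It is not vertical along its other boundary curve. We will replace this curve by a row of small necks.

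\begin{prop}\label{prop:low}
For $0<m<\frac12$ and every small $\delta>0$, there is a half bigraph in $\M^2(c)\times\R$ with $h\leq m\alpha+3\delta$ and with a boundary point where $\kappa_g\leq\kappa_1(m,0)$. Consequently, $\kappa_1(m,0)$ is the optimal bound for half bigraphs in $\M^2(c)\times\R$ with $h\leq m\alpha$.
\end{prop}

We use the conjugate Plateau construction, through the following facts; see \cite{Dan}, \cite[\S2]{MT1} and \cite[\S\S2--4]{CMT}. The Berger sphere $\mathbb E(4H^2+c,H)$ fibers over $\Sp=\M^2(4H^2+c)$.
\begin{itemize}
\item Simply connected minimal surfaces in it correspond isometrically to $H$-surfaces in $\M^2(c)\times\R$. The angle function is preserved, and the tangent part of the vertical field is rotated by $\frac\pi2$.
\item Horizontal geodesics correspond to curves of symmetry in vertical planes, and vertical geodesics to curves of symmetry in slices.
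\item The horizontal lift of the boundary of a convex geodesic polygon $T\subset\Sp$ has a vertical gap of length $2H\operatorname{Area}(T)$. If it is closed by inserting vertical segments over vertices, the resulting right-angled polygon spans a minimal graph over $T$. This graph and its conjugate extend smoothly by reflection across their sides and corners.
\end{itemize}

Let $\{e_1,e_2\}$ be an orthonormal frame with $\nabla h=se_1$. Where $\nu>0$, the conjugate surface projects locally diffeomorphically to $\Sp$, and $\{e_1,e_2/\nu\}$ projects to an orthonormal frame. Regard $h$ as a function on $\Sp$, with gradient $Dh$. Then $|Dh|=s<1$, and $\Delta h=-2H\nu$ becomes
\begin{equation}\label{eq:dual}
\dv Y_h=-2H,\qquad Y_h=\frac{Dh}{\sqrt{1-|Dh|^2}}.
\end{equation}
This is an instance of Calabi's duality, as extended by Lee \cite{Lee}. The fluxes of $Y_h$ and $\nabla h$ across corresponding curves agree, and
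\begin{equation}\label{eq:monotone}
\langle Y_h-Y_{\tilde h},Dh-D\tilde h\rangle\geq|Dh-D\tilde h|^2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:low}]
\emph{Radial solutions.} Let $d$ be the distance to a point $o\in\Sp$. For each $\mu>0$, integration of \eqref{eq:dual} gives a $1$-Lipschitz radial solution on $0<d<\operatorname{diam}\Sp$ that vanishes at $o$ and has flux $\mu$ per unit angle out of $o$. At any fixed radius it is negative if $\mu$ is small.

The surface $N_\beta^+$ gives one of these solutions, which we call $\bar h$. Indeed, let $\varsigma$ be the distance in $N_\beta^+$ to the vertical end. The metric of $\Sp$ pulls back to $d\varsigma^2+(\nu j)^2d\theta^2$, where $\nu\sim\lambda_\beta(1)\varsigma$ as $\varsigma\to0$. So $\varsigma=d$ and $\mu=1/\lambda_\beta(1)$. Hence $\max\bar h=m\alpha$, and $\bar h$ vanishes at some radius $0<R<\operatorname{diam}\Sp$.

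\emph{The Plateau problem.} Assume that $R+2\delta<\operatorname{diam}\Sp$. Let $T$ be a triangle with vertices $o,z,z'$, with a right angle at $z'$ and $d(z')=R+\delta$. Take its angle $\vartheta$ at $o$ so small that the side $zz'$ is shorter than $\delta$. This side then lies in $\{R<d<R+2\delta\}$.

Let $F_0=2H\operatorname{Area}(T)$ and $0<F<F_0$. Close the horizontal lift of $\p T$ with vertical segments of lengths $F$ over $o$ and $F_0-F$ over $z$. The conjugate of the minimal graph is a compact $H$-surface, on which we may assume $\nu\geq0$. It is bounded by three curves of symmetry in vertical planes and by two horizontal curves $\gamma_o$ and $\gamma_z$, along which $\nu=0$.

Reflect across the vertical planes and apply the maximum principle to the Jacobi function $\nu$. We find that $\nu>0$ off $\gamma_o\cup\gamma_z$, and $\nabla\nu\neq0$ on these two curves. Therefore $h$ is a $1$-Lipschitz function on $T$ which solves \eqref{eq:dual} off $\{o,z\}$, with zero Neumann data. Near $o$ and $z$, $|Y_h|$ is at most a constant divided by the distance to the vertex. The fluxes $\Phi_o(h)$ and $\Phi_z(h)$ out of these vertices have absolute values $F$ and $F_0-F$. Their sum is $F_0$ by \eqref{eq:dual}, so both are positive.

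In particular, $e_1$ is the inner conormal along $\gamma_o$, and $a=e_1(\nu)>0$ there. Since $e_2$ projects to a vector of length $\nu$, the projection of $e_1$ to $T_o\Sp$ turns with speed $a$ as we move along $\gamma_o$. It sweeps out the angle of $T$ at $o$, so
\begin{equation}\label{eq:angle}
\int_{\gamma_o}a=\vartheta,\qquad\operatorname{Length}(\gamma_o)=F.
\end{equation}

\emph{The period problem.} Let $h$ and $\tilde h$ be two of the solutions considered, on $T$ or on a circular sector of $T$ centered at $o$ or $z$. Let $\chi$ be a Lipschitz function vanishing on the part of the boundary where the Neumann condition fails. Integration by parts gives
\begin{equation}\label{eq:green}
\int\langle Y_h-Y_{\tilde h},D\chi\rangle=-\sum_{q}\chi(q)\bigl(\Phi_q(h)-\Phi_q(\tilde h)\bigr),
\end{equation}
where $q$ runs over those of $o,z$ that lie in the domain. For the solutions with parameters $F$ and $\tilde F$, the choice $\chi=h-\tilde h$ and \eqref{eq:monotone} give $\int_T|D\chi|^2\leq2\operatorname{diam}(T)|F-\tilde F|$. As the solutions are uniformly Lipschitz, $h(o)-h(z)$ is continuous in $F$.

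We claim that
\begin{equation}\label{eq:flux}
h(o)\leq h(z)\quad\Longrightarrow\quad F\geq\vartheta/\lambda_\beta(1).
\end{equation}
Normalize $h(o)=0$. By the minimum principle, $h>0$ off $\{o,z\}$, so $h-\bar h>\eta>0$ on $T\cap\{d=R\}$ for some constant $\eta$. Apply \eqref{eq:green} on $T\cap\{d\leq R\}$, with $\tilde h=\bar h$ and $\chi=(\eta-h+\bar h)_+$. The left side is non-positive by \eqref{eq:monotone}, and the right side is $-\eta(F-\vartheta/\lambda_\beta(1))$. This proves \eqref{eq:flux}.

The same argument applies on a small sector at $z$, with a radial solution centered at $z$ that is negative on the arc of the sector. It shows that $h(z)\leq h(o)$ forces a positive lower bound for $F_0-F$. Hence $h(o)-h(z)$ is positive for $F$ near $0$ and negative for $F$ near $F_0$, and we can choose $F$ with $h(o)=h(z)=0$. Successive reflections across the vertical planes then produce a half bigraph.

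\emph{Conclusion.} By \eqref{eq:angle} and \eqref{eq:flux}, some point of $\gamma_o$ has $a\leq\lambda_\beta(1)$, that is, $\kappa_g\leq\kappa_1(m,0)$. On the side $zz'$ we have $h\leq\delta$ and $\bar h\geq-2\delta$. So $\chi=(h-\bar h-3\delta)_+$ vanishes there and at $o$, and \eqref{eq:green} and \eqref{eq:monotone} give $\chi\equiv0$. Thus $h\leq m\alpha+3\delta$. The last assertion follows by applying this to values slightly smaller than $m$, since $\kappa_1$ is continuous.
\end{proof}

\section{Embedded tori in $\Sp^2\times\R$}\label{sec:tori}

\noindent Lemma~\ref{lem:annulus} shows that topology alone can force equality in Theorem~\ref{thm:pointwise}. This leads to the following classification, in which $\Sp^2=\M^2(1)$.

\begin{teor}\label{thm:tori}
Every embedded torus with constant mean curvature $H$ in $\Sp^2\times\R$ is a horizontal unduloid. Up to ambient isometries, these tori are:
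\begin{itemize}
\item the rotational torus, for each $H>0$;
\item one non-rotational torus for each integer $n\geq2$ and each $H$ such that $\cot\frac{\pi}{2n}<2H<\sqrt{n^2-1}$.
\end{itemize}
In particular, an embedded $H$-torus with $H\leq\frac12$ is rotational.
\end{teor}

\begin{proof}
A compact minimal surface in $\Sp^2\times\R$ is a slice, so we may assume $H>0$. By Alexandrov reflection, the torus is a bigraph with respect to a slice, which we take to be $h=0$. Its upper half is a half bigraph and a compact annulus. Lemma~\ref{lem:annulus} gives $t\equiv1$, and by Proposition~\ref{prop:unduloids} the torus is the image of a horizontal unduloid. The horizontal unduloids whose images are embedded tori were determined in \cite[Theorem 1.2]{MT2}, and they are those in the statement.
\end{proof}

\end{document}
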